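\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\bE{\mathbf E}
\def\bP{\mathbf P}
\def\1{\mathbf 1}
\def\x{\mathbf x}
\def\y{\mathbf y}
\def\z{\mathbf z}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cI{\mathcal I}
\def\cK{\mathcal K}
\def\cR{\mathcal R}
\def\fw{\mathfrak w}
\def\fe{\mathfrak e}
\def\sT{\mathsf T}
\def\eps{\varepsilon}
\def\dif{\mathrm d}
\allowdisplaybreaks

\begin{document}

\title[ODEs with rough Gaussian vector fields]{ODEs with rough Gaussian vector fields: the phase diagram below exponent one half}
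\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the ordinary differential equation driven by a time independent isotropic Gaussian vector field on $\R^d$ with H\"older exponent $\alpha$ and degree of compressibility $\wp$. Uniqueness away from the zeros of the field is known for $\alpha>1/2$. For $\alpha<1/2$ we prove that the regularized trajectories from a given point converge to one solution, determined by the field, if and only if $4\alpha(1+\alpha)\wp\geq d-2$. The convergence holds until the solution reaches a zero or meets its own past. The planar incompressible case is degenerate and is left aside. As an application, for compressible fields in the plane and every $\alpha\in(0,1/2)$, the equation almost surely has exactly one solution from a given point up to its first zero, although points of non-uniqueness are dense.
\end{abstract}

\maketitle
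\tableofcontents

\section{Introduction}

Let $d\geq2$, $\alpha\in(0,1)$ and $\wp\in[0,1]$. Let $U$ be a Gaussian vector field on $\R^d$ whose spectral density at high frequencies is proportional to
\begin{equation}\label{Eq-spectrum}
|\xi|^{-d-2\alpha}M(\xi),\qquad
M(\xi)=\frac{1-\wp}{d-1}\Big(\mathrm I-\frac{\xi\otimes\xi}{|\xi|^2}\Big)+\wp\,\frac{\xi\otimes\xi}{|\xi|^2}.
\end{equation}
Such a field is H\"older continuous of every order below $\alpha$. Its rough part is divergence free for $\wp=0$ and is a gradient for $\wp=1$. By Peano's theorem, the ordinary differential equation (ODE)
\begin{equation}\label{Eq-ODE}
\dot X_s=U(X_s),\qquad X_0=\x\in\R^d
\end{equation}
has solutions. For $\alpha>1/2$ they are unique away from the zeros of $U$, by a recent theorem of Colombo, Hess-Childs and Rowan \cite{CHR26}. We address the problem that remains below this exponent: for which $d$, $\wp$ and $\alpha<1/2$ does the field determine a trajectory from $\x$?

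\subsection{Main result}
We first specify the field. Fix a nonzero radial function $\varphi\in C_c^\infty(B_{1/2})$ and put
$$
K=\sqrt{\tfrac{1-\wp}{d-1}}\,\big(\Delta\varphi\,\mathrm I-\nabla^2\varphi\big)+\sqrt{\wp}\,\nabla^2\varphi .
$$
Let $W$ be an $\R^d$-valued white noise on $\R^d\times(0,\infty)$, let $\ell_j=2^{-j}$, and define the independent layers
$$
V_j(\x)=\int_{\ell_{j+1}}^{\ell_j}\!\int_{\R^d}\ell^{\alpha-\frac{d+1}2}K\Big(\frac{\x-\y}{\ell}\Big)W(\dif\y,\dif\ell),\qquad j\in\mathbb Z.
$$
Their spectral densities add up to a constant multiple of \eqref{Eq-spectrum}. We take
\begin{equation}\label{Eq-field}
U=v+\sum_{j\geq j_0}V_j,
\end{equation}
where $v$ is any random $C^1$ field of at most linear growth that is independent of the noise on $\R^d\times(0,\ell_{j_0})$. The pair formed by $v$ and this noise is denoted by $\omega$. The choice $v=0$ gives a stationary field. The choice $v=\sum_{j<j_0}(V_j-V_j(0))$ gives a field with the increments of an isotropic fractional Brownian vector field. In all cases $U(\x)\neq0$ a.s. for each fixed $\x$.

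A \emph{regularization} of \eqref{Eq-ODE} is a sequence of equations
\begin{equation}\label{Eq-reg}
\dif X^k_s=(\rho_k*U)(X^k_s)\,\dif s+\kappa_k\,\dif B_s,\qquad X^k_0=\x .
\end{equation}
Here $\rho_k$ is a smooth probability density supported in $B_{\eps_k}$, $B$ is a Brownian motion independent of $\omega$, $\kappa_k\geq0$, and $\eps_k,\kappa_k\to0$. Let $\mu^k_\omega$ be the law of $X^k$ given $\omega$. We call a probability kernel $\mu_\omega$ on $C([0,\infty);\R^d)$ a \emph{limit law} if, along a subsequence of some regularization,
\begin{equation}\label{Eq-stable}
\bE\Big[\Xi(\omega)\int f\,\dif\mu^k_\omega\Big]\to\bE\Big[\Xi(\omega)\int f\,\dif\mu_\omega\Big]
\end{equation}
for all bounded measurable $\Xi$ and bounded continuous $f$. Every regularization has limit laws, and they are carried by solutions of \eqref{Eq-ODE}. For a solution $X$, set
$$
\sT(X)=\inf\big\{s\geq0:\ U(X_s)=0\ \text{ or }\ X_s\in X([0,s))\big\}.
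$$
This time is positive when $U(\x)\neq0$.

\begin{theorem}\label{Th-Main}
Let $d\geq2$, $\alpha\in(0,1/2)$ and $\wp\in[0,1]$ with $(d,\wp)\neq(2,0)$, and let $\x\in\R^d$.
\begin{enumerate}[(a)]
\item Suppose that
\begin{equation}\label{Eq-threshold}
4\alpha(1+\alpha)\wp\geq d-2 .
\end{equation}
Then there are a time $\sT>0$ and a path $X$ on $[0,\sT)$, both measurable functions of $\omega$, such that every limit law is a.s. carried by solutions $Y$ with $\sT(Y)=\sT$ and $Y=X$ on $[0,\sT)$. For every regularization and every $S<\infty$,
\begin{equation}\label{Eq-conv}
\sup_{s<\sT\wedge S}|X^k_s-X_s|\to0\quad\text{in probability}.
\end{equation}
\item Suppose that \eqref{Eq-threshold} fails, and let $\mu$ be any limit law. Then a.s., for every $\delta>0$, the law of $X|_{[0,\delta]}$ under $\mu_\omega$ has no atoms. In particular, \eqref{Eq-ODE} a.s. has uncountably many solutions on every interval $[0,\delta]$, and no regularization converges there in probability to a function of $\omega$.
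\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}[(i)]
\item For gradient fields, \eqref{Eq-threshold} reads $\alpha\geq(\sqrt2-1)/2$ when $d=3$ and $\alpha\geq(\sqrt3-1)/2$ when $d=4$. For $d=3$ and the Kolmogorov exponent $\alpha=1/3$, it reads $\wp\geq9/16$. It always holds for $d=2$ and never holds for $d\geq5$.
\item In the plane we prove more: $X$ is the only solution of \eqref{Eq-ODE}, see Theorem \ref{Th-plane}. For $d=3,4$ we do not exclude further solutions that look ahead into the field, which no regularization produces. We make no claim about what happens after a zero is reached.
\item The mollification may be arbitrarily fine compared with $\kappa_k$. By Girsanov's theorem, the result therefore also covers the zero noise limit of $\dif X=U(X)\dif s+\kappa\,\dif B$.
\item If $(d,\wp)=(2,0)$ and $\operatorname{div}v=0$, then solutions follow the level lines of a $C^1$ stream function, so they are unique away from the zeros of $U$.
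\end{enumerate}
\end{remark}

\subsection{Motivation and previous results}
Fields with the spectrum \eqref{Eq-spectrum} are standard models for a turbulent velocity. When the field is also white in time, one obtains the Kraichnan model, whose trajectories are well understood. Gaw\c{e}dzki and Vergassola \cite{GV00} found a phase transition in this model. In dimension $n$, with a structure function of order $\chi\in(0,2)$, a trajectory is determined by the field when $\wp\geq n/\chi^2$, and it is random given the field otherwise. The picture was refined by E and Vanden-Eijnden \cite{EV00} and was established rigorously by Le Jan and Raimond \cite{LR02}. These works use that a pair of particles forms a Markov process.

For fields correlated in time the Markov property is lost. Chaves, Gaw\c{e}dzki, Horvai, Kupiainen and Vergassola \cite{CGHKV03} asked how the phases extend to such fields. They singled out the time independent ensemble as the poorly understood one, and studied it in dimension one.

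The closest rigorous work is \cite{CHR26}. It treats sums of independent finite range fields on the torus, including Gaussian fields with power law spectra. For $\alpha>1/2$ it proves the existence of a Lipschitz flow away from the zero set. For $\alpha<1/2$ it bounds the speed at which two solutions can separate, and for $d\geq4$ it constructs particular divergence free fields with non-unique trajectories. A related construction for equations with additive noise is due to Hess-Childs and Rowan \cite{HR26}. For divergence free random fields in the plane, or with a special structure in higher dimensions, Bagnara, Boutros, De Lellis and Mayboroda \cite{BBDM26} obtain the renormalization property from theorems of Morse--Sard type.

To our knowledge, no uniqueness or selection theorem below the exponent $1/2$ was available for compressible fields in dimension $d\geq2$. Theorem \ref{Th-Main} shows that the threshold for a given starting point can lie below $1/2$, and it locates this threshold exactly, including the borderline case.

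\subsection{Approach and structure}
Away from the zeros of $U$, a trajectory is locally a graph over a line, and the coordinate along this line can serve as time. The layer $V_j$ then decorrelates in time $\ell_j$. This sweeping effect, and the resulting reduction to a field of finite range in time, are the starting point of \cite{CHR26}. For a smooth weak perturbation of a constant field, the corresponding diffusion limit is due to Kesten and Papanicolaou \cite{KP79}.

Put $q=1-2\alpha$. Two trajectories at distance $r$ feel a velocity difference that decorrelates in time $r$, while their distance changes in the much longer time $r^q$. One therefore expects the distance to behave like a diffusion with generator proportional to
\begin{equation}\label{Eq-heur}
r^{2-q}\Big(\partial_r^2+\frac ar\,\partial_r\Big).
\end{equation}
This is the distance process of a Kraichnan model in dimension $d-1$, with $\chi=1+2\alpha$ and compressibility $(d-1)\wp/(d-2+\wp)$. It cannot leave $0$ when $a\leq2\alpha$, and this inequality turns out to be \eqref{Eq-threshold}.

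A limit theorem at one scale does not decide uniqueness, because two solutions that start together must cross infinitely many scales. Our main estimate, Proposition \ref{Prop-Key}, is a Dynkin formula for \eqref{Eq-heur} with relative error $r^\gamma$ at scale $r$. It holds for any two solutions that do not look ahead, and it uses no stability property of the rough equation. To prove it, we condition each layer on a past whose distance depends on the layer and on $r$. Conditioning on a shifted past is familiar from stochastic sewing \cite{Le20,Ger23}, and Young integration against averaged fields from \cite{CG16}. The passage to uniqueness follows Yamada and Watanabe \cite{YW71}. For part (b), we perturb a single fine layer and show that the trajectory moves by an amount that does not vanish with the scale of the layer.

Section \ref{Sec-Aux} localizes the equation and computes the effective diffusion matrix. Section \ref{Sec-Key} contains the Dynkin formula. Theorem \ref{Th-Main} is proved in Section \ref{Sec-Proof}. Section \ref{Sec-App} treats uniqueness in the plane and the points of non-uniqueness.

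\subsection{Notations}
\begin{itemize}
\item From now on the hypotheses of Theorem \ref{Th-Main} on $d,\alpha,\wp$ are in force, $n=d-1$ and $q=1-2\alpha$.
\item A vector $u\in\R^d$ is written as $(u^1,u^\perp)\in\R\times\R^n$. For a $d\times d$ matrix $A$, we denote by $A^\perp$ its lower right $n\times n$ block. We write $A:A'=\operatorname{tr}(A^\top A')$.
\item $[f]_{\vartheta,I}$ is the $\vartheta$-H\"older seminorm of $f$ on an interval $I$.
\item $O(r^\infty)$ stands for a quantity that is $O(r^p)$ for every $p<\infty$.
\item $C_j(\x)=\bE[V_j(\x)\otimes V_j(0)]$. This function is smooth, even, symmetric and supported in $B_{\ell_j}$. It satisfies $C_j(\x)=\ell_j^{2\alpha}C_0(\x/\ell_j)$, and $C_j(O\x)=OC_j(\x)O^\top$ for orthogonal $O$.
\end{itemize}

\section{Some auxiliary results}\label{Sec-Aux}

For a bounded set $\cB$, an integer $i\geq0$, and all $p<\infty$ and $\delta>0$, we have
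\begin{equation}\label{Eq-layer}
\Big\|\sup_{\cB}|\nabla^iV_j|\Big\|_{L^p}\leq C\ell_j^{\alpha-i-\delta},\qquad j\geq j_0 .
\end{equation}
On a cube of side $\ell_j$ this holds with $\delta=0$, by scaling and the Sobolev embedding. The general case follows by covering $\cB$ with $O(\ell_j^{-d})$ cubes and taking $p$ large. Consequently the $C^{\alpha-\delta}(\cB)$ norm of $U-v$ has all moments. By stationarity and the Borel--Cantelli lemma, $U$ a.s. has at most linear growth.

The convergence \eqref{Eq-stable} is stable convergence. We use the following standard facts about it, see \cite{JM81}.

\begin{lemma}\label{Le-stable}
Let $\mu^k_\omega$ be probability kernels on a Polish space such that the measures $\bE\mu^k_\omega$ are tight. Then a subsequence satisfies \eqref{Eq-stable} for some probability kernel $\mu_\omega$. Along this subsequence,
$$
\bE\int f(\omega,\cdot)\,\dif\mu^k_\omega\to\bE\int f(\omega,\cdot)\,\dif\mu_\omega
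$$
for each bounded measurable $f$ that is continuous in its second argument. Moreover, a.s., $\mu_\omega(O)=0$ for every open set $O$ with $\mu_\omega^k(O)\to0$.
\end{lemma}

The last assertion follows from \eqref{Eq-stable} by letting $O$ run through a countable base. Since $U$ has linear growth and $\rho_k*U\to U$ locally uniformly, the lemma shows that limit laws exist and are carried by solutions.

\subsection{Cells and causal solutions}
A \emph{cell} consists of a system of orthonormal affine coordinates $(t,x)\in\R\times\R^n$, a number $h\in(0,1)$ and an integer $m\geq2$. The representation \eqref{Eq-field} has the same form in all such coordinates. We attach to the cell the sets
$$
Q=[0,4h]\times\bar B_{5h},\qquad \cB=[0,2h]\times\bar B_{3h},\qquad \Sigma=\{0\}\times B_h,
$$
$$
\cK=\{u\in\R^d:\ 1/m<u^1<m,\ |u^\perp|<u^1/2\}.
$$
Choose a smooth map $G:\R^d\to\R^d$ that is the identity near $\bar\cK$, is constant outside a compact set, and satisfies $\inf G^1>0$ and $|G^\perp|\leq G^1$. A convex combination of $u$ and $e_1$ with a cutoff weight will do. With $F=G^\perp/G^1$, consider
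\begin{equation}\label{Eq-graph}
\dot x_t=F(U(t,x_t)),\qquad t\in[0,2h],\quad |x_0|\leq h.
\end{equation}
Since $|F|\leq1$, the graphs of solutions stay in $\cB$.

We say that a solution $X$ of \eqref{Eq-ODE} \emph{enters the cell properly} if $U(Q)\subset\cK$ and the first point of $X$ in $Q$ belongs to $\Sigma$. From this point on, $X$ runs along the graph of a solution of \eqref{Eq-graph}, which we call the graph of $X$. The graph determines the time parametrization, through $\dif s=\dif t/U^1(t,x_t)$.

We use the countable family of cells with rational $h$, with origin in $\mathbb Q^d\cup\{\x\}$, and with frame in a countable dense set.

\begin{lemma}\label{Le-cell}
Let $X$ solve \eqref{Eq-ODE}. Suppose that $U(X_{s_*})\neq0$ and $X_{s_*}\notin X([0,s_*))$. Then $X$ enters some cell of the family properly at a time $s_0\leq s_*$, and $X^1<h$ on $[s_0,s_*]$.
\end{lemma}
\begin{proof}
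Choose the first axis and $m$ so that $U(X_{s_*})\in\cK$. If $s_*=0$, take $\x$ as the origin and $h$ small. Otherwise, pick $s_1<s_*$ with $U(X([s_1,s_*]))\subset\cK$. Then $X^1$ increases on $[s_1,s_*]$, and $X([0,s_1])$ has positive distance from $X_{s_*}$. Take $h$ small, and take the origin close to the point of this arc that lies $h/2$ behind $X_{s_*}$ in the first coordinate.
\end{proof}

Fix $J\geq j_0$ with $\ell_J\leq h$. For $t\geq0$, the noise ahead of level $t$ is the noise on
$$
\cR_t=\big\{(\y,\ell):\ \ell\leq\ell_J,\ B_{\ell/2}(\y)\cap\cB\neq\emptyset,\ B_{\ell/2}(\y)\subset(t,\infty)\times\R^n\big\}.
$$
Let $\cG_t$ be the completed $\sigma$-field generated by $\omega$ without the noise on $\cR_t$. This filtration is right continuous by Kolmogorov's zero-one law. The restriction of $U$ to $(-\infty,t]\times\R^n$ is $\cG_t$-measurable. For $\eps<h$, the restriction of $U$ to the $\eps$-neighborhood of $Q^c$ is $\cG_\eps$-measurable.

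A \emph{causal kernel} is a probability kernel $\nu_\omega$, carried by solutions of \eqref{Eq-graph}, such that for every $t$ the law of $x|_{[0,t]}$ under $\nu_\omega$ is a $\cG_t$-measurable function of $\omega$.

\begin{lemma}\label{Le-causal}
Given a cell and a limit law $\mu$, there is a kernel on pairs $(X,x)$ with first marginal $\mu$ and with a causal second marginal, such that $x$ is the graph of $X$ whenever $X$ enters the cell properly. If $\x\in\Sigma$, then $(0,x_0)=\x$.
\end{lemma}
\begin{proof}
Let $s_k$ be the first time at which $X^k$ meets $Q$. If $s_k<\infty$ and $X^k_{s_k}\in\Sigma$, let $\tilde X^k$ start at this point and solve \eqref{Eq-reg} with drift $G(\rho_k*U)$ and Brownian motion $B_{s_k+\cdot}-B_{s_k}$. Otherwise let it solve the same equation from the origin of the cell, with an independent Brownian motion. By Lemma \ref{Le-stable}, the pairs $(X^k,\tilde X^k)$ converge stably along a subsequence of the one defining $\mu$. The limit $\tilde X$ solves $\dot{\tilde X}=G(U(\tilde X))$, so it runs along the graph of a solution $x$ of \eqref{Eq-graph}.

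For a path starting at level $0$, let $\pi_t$ be its last $n$ coordinates at the first time when its first coordinate equals $t$. The functional $\pi_t$ is continuous at $\tilde X$, and $\pi_t(\tilde X)=x_t$. Given $\omega$, the law of $\tilde X^k_0$ is $\cG_{\eps_k}$-measurable. By the strong Markov property, the law of $(\pi_{t'}(\tilde X^k))_{t'\leq t}$ is $\cG_{t+\eps_k}$-measurable. Measurability is preserved under weak limits in $L^2$, and $(\cG_t)$ is right continuous. Hence the law of $x$ is a causal kernel.

Finally, let $X$ enter the cell properly. Every path from $\x$ that is close to $X$ first meets $Q$ in $\Sigma$, at a time close to the entrance time of $X$. Also, for large $k$, the drifts $\rho_k*U$ and $G(\rho_k*U)$ agree on a fixed neighborhood of $Q$, so $X^k_{s_k+\cdot}$ and $\tilde X^k$ agree until they leave it. Thus, if $x$ is not the graph of $X$, the pair $(X,\tilde X)$ has a neighborhood that is null for all large $k$. By Lemma \ref{Le-stable}, such pairs carry no mass in the limit.
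\end{proof}

\subsection{The effective diffusion matrix}
We shall compare trajectories of two correlated fields. Let $\tilde W$ be a copy of $W$ independent of $\omega$, let $N\geq J$ and let $\theta\in(0,1]$. Define $\omega'$ by replacing $W$ with $\theta W+\sqrt{1-\theta^2}\,\tilde W$ on the $N$-th layer. Then $\omega'$ has the law of $\omega$. Write $U'$ and $V_j'$ for the corresponding fields, so that $U'=U$ if $\theta=1$. Set $\theta_N=\theta$ and $\theta_j=1$ for $j\neq N$. Put $\ell_*=\ell_N$ if $\theta<1$, and $\ell_*=0$ if $\theta=1$.

For $b,\z\in\R^d$ with $b\neq0$, define
\begin{equation}\label{Eq-Gamma}
\bar C_j(b,\z)=\int_\R C_j(\sigma b+\z)\,\dif\sigma,\qquad
\Gamma(b,\z)=\sum_{j\in\mathbb Z}\big[\bar C_j(b,0)-\theta_j\bar C_j(b,\z)\big].
\end{equation}
For $u\in\R^d$ and $z,\zeta,w\in\R^n$, define
\begin{gather*}
\cA(u,z)=\nabla F(u)\,\Gamma\big((1,F(u)),(0,z)\big)\,\nabla F(u)^\top,\\
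L\psi(\zeta)=\nabla^2\psi(\zeta):\Gamma(e_1,(0,\zeta))^\perp,\qquad
R_w=\Big(\mathrm I-\frac{w\otimes w}{1+|w|^2}\Big)^{1/2}.
\end{gather*}
The number $|R_wz|$ is the distance from $(0,z)$ to the line $\R(1,w)$. For $|w|\leq1$, it lies between $|z|/\sqrt2$ and $|z|$.

\begin{lemma}\label{Le-matrix}
\begin{enumerate}
\item For $b=(1,w)$ with $|w|\leq1$ and $\z=(0,z)$, the $j$-th term of \eqref{Eq-Gamma} is bounded by $C\ell_j^{2-q}$. If $\theta_j=1$, it is also bounded by $C\ell_j^{-q}|z|^2$. Moreover,
$$
|\cA|+|\nabla_u\cA|\leq C(\ell_*+|z|)^{2-q},\qquad |\nabla_z\cA|\leq C(\ell_*+|z|)^{1-q}.
$$
\item If $u\in\cK$ and $w=F(u)$, then
$$
R_w\,\cA(u,z)\,R_w=\frac{1}{u^1|u|}\,\Gamma(e_1,(0,R_wz))^\perp .
$$
\item There are constants $c_*,\Lambda_\parallel>0$ and $a\geq0$ with
\begin{equation}\label{Eq-a}
a-2\alpha=\frac{d-2-4\alpha(1+\alpha)\wp}{\Lambda_\parallel}
\end{equation}
such that, for $\theta=1$, $\psi(\zeta)=g(r)$ and $r=|\zeta|$,
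\begin{equation}\label{Eq-radial}
L\psi=c_*r^{2-q}\big(g''+ag'/r\big).
\end{equation}
For $\theta<1$, one has to add $(1-\theta)\big[c_1\ell_N^{2-q}\Delta\psi+O(r^{2-q}|\nabla^2\psi|)\big]$ to the right-hand side. Here $c_1>0$, and the constants do not depend on $\theta$ or $N$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By scaling, $\bar C_j(b,\z)=\ell_j^{2-q}\bar C_0(b,\z/\ell_j)$. The function $\bar C_0((1,w),(0,z))$ is smooth in $(w,z)$, and it is even and compactly supported in $z$. This gives the bounds for each term, and the same bounds for its derivative in $w$. Its derivative in $z$ is bounded by $C\ell_j^{1-q}(1\wedge|z|/\ell_j)$. It remains to sum over $j$, using $0<q<1$.

(2) Let $b=(1,w)$, and let $\Pi$ be the projection onto the hyperplane orthogonal to $b$. Since $|\Pi(0,z)|=|R_wz|$, there is an orthogonal matrix $O$ with $Ob=|b|e_1$ and $O\Pi(0,z)=(0,R_wz)$ for all $z$. On $\cK$ we have $F(u)=u^\perp/u^1$, so $(0,\nabla F(u)\y)=(\y-\y^1b)/u^1$. Applying $O\Pi$ gives $R_w\nabla F(u)\y=(O\y)^\perp/u^1$. By isotropy, $O\Gamma(b,\z)O^\top=\Gamma(Ob,O\z)$. Moreover, $\Gamma$ is homogeneous of degree $-1$ in $b$, and it does not change when a multiple of $b$ is added to $\z$. Since $u^1|b|=|u|$, the claim follows.

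(3) Let $\theta=1$. Integration along $e_1$ restricts the Fourier transform to $\{\xi^1=0\}$. Since $d+2\alpha=n+2-q$, polar coordinates give
$$
\Gamma(e_1,(0,\zeta))^\perp
=c\int_{\R^n}\frac{1-\cos(\xi\cdot\zeta)}{|\xi|^{n+2-q}}M(0,\xi)^\perp\,\dif\xi
=c'\int_{S^{n-1}}|e\cdot\zeta|^{2-q}M(0,e)^\perp\,\dif e
$$
with $c,c'>0$. Consider the probability measure on $S^{n-1}$ proportional to $|e\cdot\zeta|^{2-q}\dif e$. Under it, the square of the component of $e$ along $\zeta$ has mean $(2+2\alpha)/(d+2\alpha)$, and the square of each orthogonal component has mean $1/(d+2\alpha)$. Hence the eigenvalues of the matrix along $\zeta$ and orthogonal to $\zeta$ are $c''r^{2-q}$ times
$$
\Lambda_\parallel=\frac{(1-\wp)(d-2)}{d-1}+(2+2\alpha)\wp
\quad\text{and}\quad
\Lambda_\perp=\frac{(1-\wp)(d-1+2\alpha)}{d-1}+\wp .
$$
We have $\Lambda_\parallel>0$ because $(d,\wp)\neq(2,0)$. This proves \eqref{Eq-radial} with $a=(d-2)\Lambda_\perp/\Lambda_\parallel$. Direct expansion gives
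$$
(d-2)\Lambda_\perp-2\alpha\Lambda_\parallel=d-2-4\alpha(1+\alpha)\wp,
$$
which is \eqref{Eq-a}.

For $\theta<1$, the matrix has the extra term $(1-\theta)\bar C_N(e_1,(0,\zeta))^\perp$. By isotropy and scaling, $\bar C_N(e_1,0)^\perp=c_1\ell_N^{2-q}\mathrm I$. The constant $c_1$ is positive because $M(0,\xi)^\perp$ has positive trace. By the bounds in (1), replacing $0$ with $(0,\zeta)$ changes this matrix by at most $C\min(\ell_N^{2-q},\ell_N^{-q}r^2)\leq Cr^{2-q}$.
\end{proof}

\section{Estimates for pairs of solutions}\label{Sec-Key}

In this section we fix a cell and work under the following hypothesis.

\begin{enumerate}
\item[\bf(H)] The norm $\|v\|_{C^1(\cB)}$ is bounded by a constant. There is a filtration $(\cF_t)$ such that $v$ and the restrictions of $W,\tilde W$ to the complement of $\cR_t$ are $\cF_t$-measurable, while the restriction of $(W,\tilde W)$ to $\cR_t$ is independent of $\cF_t$. The processes $x$ and $y$ are adapted solutions of \eqref{Eq-graph} for $U$ and $U'$, respectively.
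\end{enumerate}

The bound on $v$ can be arranged by conditioning on an event of probability close to one that depends only on $v$. We do this without further mention. The rest of (H) holds when $x$ and $y$ are sampled independently from causal kernels $\nu_\omega$ and $\nu'_{\omega'}$. Indeed, the law of the two paths up to level $t$, given $v,W,\tilde W$, then does not depend on the noise on $\cR_t$.

Set
$$
z_t=x_t-y_t,\qquad \zeta_t=R_{\dot x_t}z_t,\qquad
\tau_*=h\wedge\inf\{t:\ U(t,x_t)\notin\cK\}.
$$
For $t<\tau_*$, let $c_t=1/(u^1|u|)$ with $u=U(t,x_t)$. This process is bounded above and below by positive constants. Our aim is the following approximate Dynkin formula.

\begin{proposition}\label{Prop-Key}
There are $\gamma,r_*>0$ with the following property. Let $0<\eps<\bar r\leq r_*$, with $\eps=\ell_N$ if $\theta<1$, and write $\langle\zeta\rangle=\eps+|\zeta|$. Let $\Psi\in C^3(\R^n)$ be radial, and let $\fw$ be a positive function on $(0,\infty)$. Suppose that, for some constant $A_0$,
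$$
\fw(r)\leq A_0\fw(r')\ \text{ for }\ \tfrac12\leq\tfrac r{r'}\leq2,\qquad
|\nabla^i\Psi(\zeta)|\leq A_0\,\fw(\langle\zeta\rangle)\langle\zeta\rangle^{-i}\ \text{ for }\ i=1,2,3.
$$
Put $\fe(\zeta)=(\langle\zeta\rangle\wedge\bar r)^\gamma\,\fw(\langle\zeta\rangle)$. Then, for every stopping time $\tau\leq\tau_*$,
\begin{equation}\label{Eq-Dynkin}
\begin{aligned}
&\Big|\bE\Big[\Psi(\zeta_\tau)-\Psi(\zeta_0)-\int_0^\tau c_tL\Psi(\zeta_t)\,\dif t\Big]\Big|\\
&\qquad\leq A_1\,\bE\Big[\fe(\zeta_0)+\fe(\zeta_\tau)+\int_0^\tau\langle\zeta_t\rangle^{-q}\,\fe(\zeta_t)\,\dif t\Big]+A_2\sup_{r\leq1}r^2\fw(r).
\end{aligned}
\end{equation}
The constant $A_1$ depends only on $A_0$, the cell, the parameters of the field and the bound on $v$. The constant $A_2$ depends in addition on $\bar r$.
\end{proposition}

We prove this one scale at a time. Fix exponents
$$
q<\beta<\frac q{1-\alpha}<1,\qquad 0<\eta<\min\Big(\frac{\alpha^2}8,\,1-\beta\Big),
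$$
and define $\gamma>0$ by
$$
2\gamma=\min\Big\{\alpha^2-6\eta,\ \frac{\eta q}2,\ 2\alpha\eta,\ q-\beta(1-\alpha),\ \alpha\beta,\ \frac{\beta-q}2\Big\}.
$$
For a scale $r\in(0,r_*]$ with $r\geq\ell_*$, put
$$
T_-=r^{1+\eta},\qquad T=r^{1-\eta},\qquad\lambda=r^\beta .
$$
Thus $T_-<r<T<\lambda<r^q$. We take $r_*$ small, and in particular such that $\lambda\leq\ell_J$. Note that $V_j'=V_j$ whenever $\ell_j>r$.

For a random variable $Z$ and a number $b$, we write $Z\prec b$ if $\|Z\|_{L^p}\leq C_{p,\delta}\,r^{-\delta}b$ for all $p<\infty$ and $\delta>0$. In bounds for the $j$-th layer, the factor $r^{-\delta}$ is replaced by $(r\ell_j)^{-\delta}$. All sums over $j$ below are geometric, so this makes no difference after summation. By H\"older's inequality, such bounds can be multiplied.

By \eqref{Eq-layer}, we have $\sup_\cB|\nabla^iV_j|\prec\ell_j^{\alpha-i}$ and $\sup_\cB|U-U'|\prec r^\alpha$. The $C^{\alpha-\delta}$ norms of $U,U'$ on $\cB$ and of $\dot x,\dot y$ on $[0,2h]$ have all moments. By (H) and the support property of $K$, for $j\geq J$ and $\ell_j\leq t\leq2h$,
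\begin{equation}\label{Eq-fresh}
\text{the field }(V_j,V_j')(t,\cdot)\text{ on }\bar B_{3h}\text{ is centered and independent of }\cF_{t-\ell_j}.
\end{equation}
In the rest of this section, $\nabla$ acts on fields in the last $n$ variables.

\begin{lemma}\label{Le-average}
Let $\Theta$ be a bounded adapted matrix process, and let $p_t=\vartheta x_t+(1-\vartheta)y_t$ with $\vartheta\in[0,1]$. Suppose that the $C^{\alpha-\delta}$ norm of $\Theta$ has all moments for each small $\delta>0$. Then, for $j\geq J$, $i\in\{0,1\}$ and $t'\leq t$,
$$
\int_{t'}^t\Theta_\sigma\nabla^iV_j(\sigma,p_\sigma)\,\dif\sigma\prec
\ell_j^{1-i}\Big(\ell_j^{-q/2}(t-t')^{1/2}+\ell_j^{-q}(t-t')\Big).
$$
The same holds for $V_j'$.
\end{lemma}
\begin{proof}
Write $\ell=\ell_j$. The part of the integral over $\sigma\leq t'+\ell$ is $\prec\ell^{\alpha-i}\min(\ell,t-t')$. For $\sigma>t'+\ell$, we replace the integrand by
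$$
Z_\sigma=\Theta_{\sigma-\ell}\,\nabla^iV_j\big(\sigma,\,p_{\sigma-\ell}+\ell\dot p_{\sigma-\ell}\big).
$$
We have $\Theta_\sigma-\Theta_{\sigma-\ell}\prec\ell^\alpha$ and $p_\sigma-p_{\sigma-\ell}-\ell\dot p_{\sigma-\ell}\prec\ell^{1+\alpha}$. So the integrand changes by a term $\prec\ell^{2\alpha-i}=\ell^{1-i-q}$.

The variable $Z_\sigma$ is $\cF_\sigma$-measurable, and it is centered given $\cF_{\sigma-\ell}$ by \eqref{Eq-fresh}. Cut the interval into blocks of length $\ell$. The integrals of $Z$ over the even blocks are martingale differences, and so are those over the odd blocks. The Burkholder inequality gives $\int Z_\sigma\,\dif\sigma\prec\ell^{\alpha-i}(\ell(t-t'))^{1/2}$, and $\alpha+\frac12=1-\frac q2$.
\end{proof}

The next lemma says that a separation of size $r$ moves no faster than the diffusion \eqref{Eq-heur}.

\begin{lemma}\label{Le-modulus}
Let $\cI$ be the random family of intervals $I\subset[0,2h]$ of length $\lambda$ with $\min_I|z|\leq4r$. Then
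$$
\sup_{I\in\cI}\,[z]_{1/2,I}\prec r^{1-q/2}.
$$
\end{lemma}
\begin{proof}
We have $\dot z_t=\Theta_t\,(U(t,x_t)-U'(t,y_t))$, where
$$
\Theta_t=\int_0^1\nabla F\big(\vartheta U(t,x_t)+(1-\vartheta)U'(t,y_t)\big)\,\dif\vartheta .
$$
Splitting the layers at scale $r$ gives $\dot z=\dot Az+r\dot H$, with
\begin{gather*}
\dot A_t=\Theta_t\int_0^1\nabla\Big(v+\sum_{\ell_j>r}V_j\Big)(t,y_t+\vartheta z_t)\,\dif\vartheta,\\
r\dot H_t=\Theta_t\sum_{\ell_j\leq r}\big(V_j(t,x_t)-V_j'(t,y_t)\big).
\end{gather*}
We sum the bounds of Lemma \ref{Le-average}. The field $v$ and the layers $j<J$ contribute a term $\prec|t-t'|$. For $|t-t'|\leq2\lambda\leq2r^q$, the increments of $A$ and $H$ are therefore $\prec r^{-q/2}|t-t'|^{1/2}$. By \eqref{Eq-layer}, they are also $\prec r^{\alpha-1}|t-t'|=r^{-q/2-1/2}|t-t'|$. For small $\delta>0$, interpolation yields
$$
\|A_t-A_{t'}\|_{L^p}+\|H_t-H_{t'}\|_{L^p}\leq C_{p,\delta}\,r^{-q/2-3\delta}|t-t'|^{1/2+2\delta}.
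$$
Put $\varsigma=\frac12+\delta$ and $b=r^{-q/2-4\delta}$. Apply Kolmogorov's criterion on $O(1/\lambda)$ overlapping intervals of length $2\lambda$, and then Markov's inequality. Outside an event of probability $O(r^\infty)$, we obtain $[A]_{\varsigma,I}+[H]_{\varsigma,I}\leq b$ for every interval $I$ of length $\lambda$.

Young's inequality \cite{You36} states that
$$
\Big|\int_{t'}^t\dot A_\sigma(z_\sigma-z_{t'})\,\dif\sigma\Big|\leq C_\varsigma[A]_{\varsigma,I}[z]_{\varsigma,I}|t-t'|^{2\varsigma},\qquad t,t'\in I.
$$
For $I\in\cI$ we have $\sup_I|z|\leq4r+\lambda^\varsigma[z]_{\varsigma,I}$, and hence
$$
[z]_{\varsigma,I}\leq5rb+Cb\lambda^\varsigma[z]_{\varsigma,I}.
$$
If $4\delta<(\beta-q)/2$, then $b\lambda^\varsigma\to0$ as $r\to0$. For small $r$ we can thus absorb the last term, and $[z]_{1/2,I}\leq10\,r^{1-q/2-4\delta}$. On the exceptional event, and for the remaining values of $r$, we use $|\dot z|\leq2$. Since $\delta$ is arbitrary, the lemma follows.
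\end{proof}

We can now identify the generator.

\begin{lemma}\label{Le-generator}
Let $t_0\in[0,h]$ and $t=t_0+\lambda$. Let $\phi\in C^3(\R^n)$ be an $\cF_{t_0}$-measurable random function such that $\nabla\phi$ is supported in $\bar B_{4r}$ and $|\nabla^i\phi|\leq r^{-i}$ for $i=1,2,3$. Let $E$ be the event that $z_\sigma\in\operatorname{supp}\nabla\phi$ for some $\sigma\in[t_0,t]$. Then
$$
\Big|\bE\big[\nabla\phi(z_t)\cdot\dot z_t\big]-\bE\big[\nabla^2\phi(z_{t_0}):\cA(U(t_0,x_{t_0}),z_{t_0})\big]\Big|
\leq Cr^{\gamma-q}\,\bP(E)+O(r^\infty).
$$
\end{lemma}
\begin{proof}
Call a random variable \emph{negligible} if it vanishes outside $E$ and is $\prec r^{2\gamma-q}$. Such a variable exceeds $r^{\gamma-q}$ with probability $O(r^\infty)$. Its expectation is therefore at most $r^{\gamma-q}\bP(E)+O(r^\infty)$ in absolute value. Every error term below is a sum of expressions that each contain a derivative of $\phi$ at a point $z_\sigma$ with $\sigma\in[t_0,t]$. So it vanishes outside $E$, and we only need to bound it on $E$.

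On $E$, Lemma \ref{Le-modulus} gives, uniformly in $\sigma\in[t_0,t]$,
\begin{equation}\label{Eq-onE}
z_\sigma\prec r,\qquad z_t-z_\sigma\prec r^{1-q/2}(t-\sigma)^{1/2},\qquad\dot z_\sigma\prec r^\alpha .
\end{equation}
Put $t_1=t-T$, and write $\bE_1$ for the conditional expectation given $\cF_{t_1}$. The quantities
$$
u=U(t_1,x_{t_1}),\quad w=F(u),\quad D=\nabla F(u),\quad
\hat x_\sigma=x_{t_1}+(\sigma-t_1)w,\quad\hat y_\sigma=y_{t_1}+(\sigma-t_1)w
$$
are $\cF_{t_1}$-measurable, and $\hat x_\sigma-\hat y_\sigma=z_{t_1}$. On $E$, for $\sigma\in[t_1,t]$,
\begin{equation}\label{Eq-lines}
|U(\sigma,x_\sigma)-u|+|U'(\sigma,y_\sigma)-u|\prec T^\alpha,\qquad
|x_\sigma-\hat x_\sigma|+|y_\sigma-\hat y_\sigma|\prec T^{1+\alpha}.
\end{equation}
Taylor's formula at $u$ gives
\begin{equation}\label{Eq-Taylor}
\dot z_t=D\big(U(t,x_t)-U'(t,y_t)\big)+\mathcal Q\big(U(t,x_t)-u\big)-\mathcal Q\big(U'(t,y_t)-u\big)+\mathrm{Rem},
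\end{equation}
where $\mathcal Q(\y)=\frac12\nabla^2F(u)[\y,\y]$ and $\mathrm{Rem}\prec T^{3\alpha}$. The term $\nabla\phi(z_t)\cdot\mathrm{Rem}$ is negligible. We treat the quadratic terms first, and then the linear term in three ranges of layers.

\emph{Step 1: the quadratic terms.} Replacing $(z_t,x_t,y_t)$ by $(z_{t_1},\hat x_t,\hat y_t)$ produces an error
$$
\prec r^{-1}T^{2\alpha}\big(T^{\alpha^2}+T^{1+\alpha}/r\big),
$$
which is negligible. Let $\bar U=\bE_1U(t,\cdot)$. By \eqref{Eq-fresh}, only $v$ and the layers with $\ell_j>T$ contribute to $\bar U$. Hence $\bar U=\bE_1U'(t,\cdot)$ as well, and $\sup|\nabla\bar U|\prec T^{\alpha-1}$. By Jensen's inequality, $\bar U(\hat x_t)-u\prec T^\alpha$.

The fields $U(t,\cdot)-\bar U$ and $U'(t,\cdot)-\bar U$ are Wiener integrals over $\cR_{t_1}$. They are centered and independent of $\cF_{t_1}$. Their covariance matrix at a point of $\bar B_{3h}$ is the same for both fields and for all points. These covariances therefore cancel, and the conditional expectation of the quadratic terms is
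$$
\nabla\phi(z_{t_1})\cdot\big[\mathcal Q(\bar U(\hat x_t)-u)-\mathcal Q(\bar U(\hat y_t)-u)\big]
\prec r^{-1}\cdot T^\alpha\cdot rT^{\alpha-1}=T^{-q}.
$$
This is negligible.

\emph{Step 2: the coarse layers.} The field $v$ and the layers with $\ell_j>\lambda$ contribute a term $\prec r^{-1}\cdot r\lambda^{\alpha-1}$, which is negligible. Now let $T<\ell_j\leq\lambda$, $\sigma=t-\ell_j$ and $\tilde x=x_\sigma+\ell_j\dot x_\sigma$. We compare the contribution $\nabla\phi(z_t)\cdot D\,[V_j(t,x_t)-V_j(t,x_t-z_t)]$ with
$$
\nabla\phi(z_\sigma)\cdot\nabla F(U(\sigma,x_\sigma))\big[V_j(t,\tilde x)-V_j(t,\tilde x-z_\sigma)\big].
$$
The latter has mean zero by \eqref{Eq-fresh}. We have $D-\nabla F(U(\sigma,x_\sigma))\prec\ell_j^\alpha$ and $x_t-\tilde x\prec\ell_j^{1+\alpha}$. Together with \eqref{Eq-onE}, this shows that the difference of the two expressions is
$$
\prec\ell_j^{\alpha-1}\big(r^{-q/2}\ell_j^{1/2}+\ell_j^\alpha\big)=(r\ell_j)^{-q/2}+\ell_j^{-q}.
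$$
The sum over $j$ is $\prec(rT)^{-q/2}=r^{\eta q/2-q}$, which is negligible.

\emph{Step 3: the fine layers.} Let $\ell_j\leq T_-$, and define $\sigma$ and $\tilde x$ as in Step 2. The variable $\nabla\phi(z_\sigma)\cdot DV_j(t,\tilde x)$ has mean zero. By \eqref{Eq-onE}, it differs from $\nabla\phi(z_t)\cdot DV_j(t,x_t)$ by a term
$$
\prec r^{\alpha-2}\ell_j^{1+\alpha}+r^{-1}\ell_j^{2\alpha}\leq2r^{-1}\ell_j^{2\alpha}.
$$
The same argument applies to $V_j'(t,y_t)$. The sum over $j$ is $\prec r^{-1}T_-^{2\alpha}=r^{2\alpha\eta-q}$, which is negligible.

\emph{Step 4: the intermediate layers.} Write $\sum^*$ for the sum over $T_-<\ell_j\leq T$, and put $V=\sum^*V_j$ and $V'=\sum^*V_j'$. The remaining contribution is $\Phi(x_t,y_t)$, where
$$
\Phi(x,y)=\nabla\phi(x-y)\cdot D\big(V(t,x)-V'(t,y)\big).
$$
We have $\sup|\nabla^i\Phi|\prec r^{-1}T^\alpha T_-^{-i}$ for $i\leq2$. Define
$$
P=\int_{t_1}^tD\big(U(\sigma,\hat x_\sigma)-u\big)\,\dif\sigma,\qquad
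P'=\int_{t_1}^tD\big(U'(\sigma,\hat y_\sigma)-u\big)\,\dif\sigma .
$$
By \eqref{Eq-graph} and \eqref{Eq-lines}, both $x_t-\hat x_t-P$ and $y_t-\hat y_t-P'$ are $\prec T^{1+\alpha+\alpha^2}$. Expanding $\Phi$ at $(\hat x_t,\hat y_t)$, we obtain
\begin{equation}\label{Eq-expand}
\begin{aligned}
\Phi(x_t,y_t)={}&\Phi(\hat x_t,\hat y_t)+\nabla\phi(z_{t_1})\cdot D\big[\nabla V(t,\hat x_t)P-\nabla V'(t,\hat y_t)P'\big]\\
&+\nabla^2\phi(z_{t_1}):\big[D\big(V(t,\hat x_t)-V'(t,\hat y_t)\big)\otimes(P-P')\big]+\mathrm{Rem}',
\end{aligned}
\end{equation}
where
$$
\mathrm{Rem}'\prec r^{-1}T^\alpha\big(T_-^{-1}T^{1+\alpha+\alpha^2}+T_-^{-2}T^{2+2\alpha}\big)\leq2r^{\alpha^2-6\eta-q}.
$$
So $\mathrm{Rem}'$ is negligible.

We apply $\bE_1$ to the other three terms. The first one gives zero by \eqref{Eq-fresh}. The fields $V(t,\cdot)$ and $V'(t,\cdot)$ are Wiener integrals over $\cR_{t_1}$. Therefore, for $x,y\in\bar B_{3h}$,
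\begin{align*}
\bE_1[V(t,x)\otimes U(\sigma,y)]&=\bE_1[V'(t,x)\otimes U'(\sigma,y)]=\sideset{}{^*}\sum C_j(t-\sigma,x-y),\\
\bE_1[V(t,x)\otimes U'(\sigma,y)]&=\bE_1[V'(t,x)\otimes U(\sigma,y)]=\sideset{}{^*}\sum\theta_jC_j(t-\sigma,x-y).
\end{align*}
These identities can be differentiated in $x$. Since $\hat x_t-\hat x_\sigma=\hat y_t-\hat y_\sigma$, the products $\nabla V(t,\hat x_t)P$ and $\nabla V'(t,\hat y_t)P'$ have the same conditional expectation. Thus the second term of \eqref{Eq-expand} also gives zero.

With $b=(1,w)$ and $\z=(0,z_{t_1})$, the third term gives $\nabla^2\phi(z_{t_1}):D\,\Gamma^*D^\top$, where
\begin{align*}
\Gamma^*&=\sideset{}{^*}\sum\int_0^T\big[2C_j(\sigma b)-\theta_jC_j(\sigma b+\z)-\theta_jC_j(\sigma b-\z)\big]\,\dif\sigma\\
&=\sideset{}{^*}\sum\big[\bar C_j(b,0)-\theta_j\bar C_j(b,\z)\big].
\end{align*}
Here we used that $C_j$ is even and is supported in $B_T$.

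\emph{Step 5: conclusion.} By Lemma \ref{Le-matrix}(1), $\Gamma^*-\Gamma(b,\z)\prec T_-^{2-q}+r^2T^{-q}$. After multiplication by $|\nabla^2\phi|\leq r^{-2}$, this is negligible. We are left with $\nabla^2\phi(z_{t_1}):\cA(u,z_{t_1})$. By Lemma \ref{Le-matrix}(1) and \eqref{Eq-onE}, replacing $(u,z_{t_1})$ by $(U(t_0,x_{t_0}),z_{t_0})$ produces an error $\prec r^{-q}(\lambda^\alpha+r^{-q/2}\lambda^{1/2})$. This is negligible too.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop-Key}]
\emph{Step 1: one scale.} Let $(S,S^*)$ be one of the two pairs of sets
$$
\big(\{r/2\leq|\zeta|\leq2r\},\ \{r/4\leq|\zeta|\leq4r\}\big)\qquad\text{or}\qquad\big(\bar B_{2r},\ \bar B_{4r}\big).
$$
Let $\psi$ be radial, with $\nabla\psi$ supported in $S$ and $|\nabla^i\psi|\leq r^{-i}$ for $i=1,2,3$. We claim that
\begin{equation}\label{Eq-onescale}
\begin{aligned}
&\Big|\bE\Big[\psi(\zeta_\tau)-\psi(\zeta_0)-\int_0^\tau c_tL\psi(\zeta_t)\,\dif t\Big]\Big|\\
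&\qquad\leq Cr^\gamma\,\bE\Big[\1_{S^*}(\zeta_0)+\1_{S^*}(\zeta_\tau)+r^{-q}\int_0^\tau\1_{S^*}(\zeta_t)\,\dif t\Big]+Cr^3 .
\end{aligned}
\end{equation}
The slope $\dot x$ is not differentiable, so we average it. Put
$$
w_t=\frac1\lambda\int_{t-\lambda}^t\dot x_{\sigma\vee0}\,\dif\sigma,\qquad\phi_t(z)=\psi(R_{w_t}z).
$$
The process $w$ is adapted, $\sup_t|w_t-\dot x_t|\prec\lambda^\alpha$ and $\sup_t|\dot w_t|\prec\lambda^{\alpha-1}$. By the chain rule,
\begin{equation}\label{Eq-chain}
\phi_\tau(z_{\tau+\lambda})-\phi_0(z_\lambda)=\int_0^h\1_{\{t<\tau\}}\big[\nabla\phi_t(z_{t+\lambda})\cdot\dot z_{t+\lambda}+(\partial_t\phi_t)(z_{t+\lambda})\big]\,\dif t .
\end{equation}

Outside an event of probability $O(r^\infty)$, we have $|w_t-\dot x_t|\leq r^\gamma$ and $|\dot w_t|\leq r^{\gamma-q}$ for all $t$. By Lemma \ref{Le-modulus}, we may also require that $z$ oscillates by at most $r^{1+\gamma}$ on each interval of $\cI$. On this good event there are two possibilities for each $t\leq h$. If $[t,t+\lambda]\notin\cI$, then $\zeta_t$ and all the points $R_{w_t}z_\sigma$ with $\sigma\in[t,t+\lambda]$ lie outside $\bar B_{2r}$, where $\psi$ is constant. If $[t,t+\lambda]\in\cI$, then all these points are within $Cr^{1+\gamma}\leq r/4$ of $\zeta_t$. In both cases,
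\begin{align*}
|\phi_t(z_{t+\lambda})-\psi(\zeta_t)|&\leq Cr^\gamma\1_{S^*}(\zeta_t),\\
|(\partial_t\phi_t)(z_{t+\lambda})|&\leq Cr^{\gamma-q}\1_{S^*}(\zeta_t),\\
\big|\nabla^2\phi_t(z_t):\cA(U(t,x_t),z_t)-c_tL\psi(\zeta_t)\big|&\leq Cr^{\gamma-q}\1_{S^*}(\zeta_t)\qquad(t<\tau).
\end{align*}
The last line uses parts (1) and (2) of Lemma \ref{Le-matrix}. Outside the good event, the left-hand sides are bounded by a fixed negative power of $r$.

Now take expectations in \eqref{Eq-chain}. For each $t$, apply Lemma \ref{Le-generator} with $t_0=t$ to the function $\1_{\{t<\tau\}}\phi_t$. On the good event, the event $E$ of that lemma implies $t<\tau$ and $\zeta_t\in S^*$. This proves \eqref{Eq-onescale}.

\emph{Step 2: summation.} Write $\Psi(\zeta)=g(|\zeta|)$ and $r_k=2^k\eps$ for $k\geq0$. Take a smooth dyadic partition of unity $(\chi_k)$ on $[0,\infty)$, with $\chi_0$ supported in $[0,2\eps]$ and $\chi_k$ supported in $[r_k/2,2r_k]$ for $k\geq1$. Let $\psi_k$ be the radial function with radial derivative $\chi_kg'$ and $\psi_k(0)=0$. Then $\Psi=\Psi(0)+\sum_k\psi_k$, and $|\nabla^i\psi_k|\leq C\fw(r_k)r_k^{-i}$ for $i=1,2,3$.

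For $r_k\leq\bar r$ we apply \eqref{Eq-onescale}. On the corresponding set $S^*$, the quantity $\langle\zeta\rangle$ is comparable to $r_k$, and these sets have bounded overlap. The sum of the errors is therefore at most the first term on the right of \eqref{Eq-Dynkin}, plus $C\sum_kr_k^3\fw(r_k)$.

Since $|\zeta_t|\leq6$, the number of relevant indices with $r_k>\bar r$ is bounded in terms of $\bar r$. For these indices, $\psi_k$ and $L\psi_k$ are bounded by $C(\bar r)\fw(r_k)$. These terms and the last sum are both bounded by the second term on the right of \eqref{Eq-Dynkin}.
\end{proof}

\section{Proof of the main result}\label{Sec-Proof}

By \eqref{Eq-a}, condition \eqref{Eq-threshold} is equivalent to $a\leq2\alpha$. We first apply Proposition \ref{Prop-Key} in each of the two phases.

\begin{lemma}\label{Le-unique}
Assume {\rm(H)}, $\theta=1$ and $a\leq2\alpha$.
\begin{enumerate}
\item If $x_0=y_0$, then $x=y$ on $[0,\tau_*]$ almost surely.
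\item If $a<2\alpha$ and $|z_0|\leq\delta$ with $\delta$ small, then $\bE\int_0^{\tau_*}\1_{\{z_t\neq0\}}\,\dif t\leq C\delta^{q/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $|z_0|\leq\delta$, where $\delta\geq0$. For $0<r_0\leq\bar r$, put
$$
f(r)=\big(1+(r/r_0)^\gamma\big)^{-2/\gamma},\qquad g(r)=\int_0^r\sigma^{q-1}f(\sigma)\,\dif\sigma .
$$
These functions satisfy
\begin{equation}\label{Eq-f}
r^2f(r)\leq r_0^2,\qquad r^qf(r)\leq g(r),\qquad(r\wedge\bar r)^\gamma f(r)\leq-\bar r^{\,\gamma}\,rf'(r).
\end{equation}
The last inequality holds because $-rf'(r)\geq(1\wedge r/r_0)^\gamma f(r)$.

We remove the singularity of $g$ at $0$ by a logarithmic cutoff. Let $\chi$ be smooth, equal to $1$ on $(-\infty,\frac12]$ and equal to $0$ on $[1,\infty)$. Put $\chi_\eps(r)=\chi(\log r/\log\eps)$. Let $\Psi_\eps$ be the radial function with $\Psi_\eps(0)=0$ and radial derivative $r^{q-1}f\chi_\eps$. It satisfies the assumptions of Proposition \ref{Prop-Key} with $\fw(r)=r^qf(r)$, and with $A_0$ independent of $\eps$ and $r_0$. By \eqref{Eq-radial},
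$$
L\Psi_\eps=c_*\big[r(f\chi_\eps)'+(a-2\alpha)f\chi_\eps\big].
$$
Since $|r\chi_\eps'|\leq C/|\log\eps|$, this converges boundedly to $c_*[rf'+(a-2\alpha)f]\1_{\{r>0\}}$ as $\eps\to0$.

Let $\eps\to0$ in \eqref{Eq-Dynkin}, and use \eqref{Eq-f}. With $Z_t=|\zeta_t|$ and
$$
\mathcal E=\bE\,g(Z_\tau)+\bE\int_0^\tau Z_t|f'(Z_t)|\1_{\{Z_t>0\}}\,\dif t,
$$
we obtain
$$
\mathcal E+(2\alpha-a)\,\bE\int_0^\tau f(Z_t)\1_{\{Z_t>0\}}\,\dif t\leq C\bar r^{\,\gamma}\mathcal E+C\delta^q+C(\bar r)\,r_0^2 .
$$
The quantity $\mathcal E$ is finite. We fix $\bar r$ with $C\bar r^{\,\gamma}\leq\frac12$ and absorb the first term on the right. Since $g(r_0)\geq cr_0^q$, and $f\geq c$ on $[0,r_0]$, it follows that
\begin{equation}\label{Eq-final}
r_0^q\,\bP(Z_\tau\geq r_0)+(2\alpha-a)\,\bE\int_0^\tau\1_{\{0<Z_t\leq r_0\}}\,\dif t\leq C(\delta^q+r_0^2).
\end{equation}

For (1), take $\delta=0$ and $\tau=t\wedge\tau_*$, and let $r_0\to0$. For (2), take $r_0=\sqrt\delta$. Then \eqref{Eq-final} with $\tau=t\wedge\tau_*$ gives $\bP(Z_t\geq r_0,\ t<\tau_*)\leq C\delta^{q/2}$ for each $t$. With $\tau=\tau_*$, it bounds the expected time spent in $(0,r_0]$ by $C\delta^q$.
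\end{proof}

\begin{lemma}\label{Le-separate}
Assume $a>2\alpha$, and fix $p$ with $\max(0,1-a)<p<q$. Then there is $\theta<1$ such that, under {\rm(H)} and for all large $N$,
$$
\bE\int_0^{\tau_*}(\ell_N+|z_t|)^{p-q}\,\dif t\leq C,
$$
with $C$ independent of $N$.
\end{lemma}
\begin{proof}
Since $a>0$, we have $n\geq2$. Let $\eps=\ell_N$, $r=|\zeta|$ and $\Psi(\zeta)=g(r)=(\eps^2+r^2)^{p/2}$. For $b\geq0$,
$$
g''+bg'/r=p(\eps^2+r^2)^{p/2-2}\big[(1+b)\eps^2+(p-1+b)r^2\big].
$$
This is at least $c\langle\zeta\rangle^{p-2}$ both for $b=a$ and for $b=n-1$. Also $|\nabla^2\Psi|\leq C\langle\zeta\rangle^{p-2}$. By Lemma \ref{Le-matrix}(3),
$$
L\Psi\geq\langle\zeta\rangle^{p-2}\Big[\big(c-C(1-\theta)\big)r^{2-q}+c(1-\theta)\eps^{2-q}\Big].
$$
We fix $\theta<1$ close enough to $1$ to get $L\Psi\geq c'\langle\zeta\rangle^{p-q}$, with $c'>0$ independent of $N$. Now apply Proposition \ref{Prop-Key} with $\fw(r)=r^p$. Since $\zeta$ is bounded,
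$$
\bE\int_0^{\tau_*}\langle\zeta_t\rangle^{p-q}\,\dif t\leq C\bar r^{\,\gamma}\,\bE\int_0^{\tau_*}\langle\zeta_t\rangle^{p-q}\,\dif t+C(\bar r).
$$
It remains to choose $\bar r$ small and to use $|\zeta_t|\leq|z_t|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th-Main}]
{\bf Case (a).} Let $\mu$ and $\mu'$ be two limit laws. Given $\omega$, sample $X$ and $Y$ independently from $\mu_\omega$ and $\mu'_\omega$. Fix a cell. Lemma \ref{Le-causal} attaches to $X$ and $Y$ two solutions $x$ and $y$ that satisfy (H) with $\theta=1$. On the $\cF_0$-measurable event $\{x_0\neq y_0\}$ we replace $y$ by $x$, and then we apply Lemma \ref{Le-unique}(1). Note that $\tau_*=h$ when $U(Q)\subset\cK$. Hence the following holds a.s. for every cell of our countable family: if $X$ and $Y$ enter the cell properly at the same point, then their graphs agree on $[0,h]$.

Let $s_*$ be the supremum of the times up to which $X=Y$. Suppose that $s_*<\sT(X)$. Lemma \ref{Le-cell} provides a cell that $X$, and therefore also $Y$, enters properly at a time $s_0\leq s_*$, with $X^1<h$ on $[s_0,s_*]$. The two graphs agree on $[0,h]$, and they determine the time parametrizations. So $X=Y$ beyond $s_*$, a contradiction. Thus $X=Y$ on $[0,\sT(X))$. By symmetry, $\sT(X)=\sT(Y)$.

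Taking $\mu'=\mu$, we see that $\sT(X)$ and the path up to this time are constant under $\mu_\omega$. They therefore define measurable functions $\sT$ and $X$ of $\omega$. Taking $\mu'$ arbitrary gives the first assertion. Finally, every subsequence of a regularization has a further subsequence that converges to a limit law. Applying Lemma \ref{Le-stable} to
$$
f(\omega,Y)=1\wedge\sup_{s<\sT\wedge S}|Y_s-X_s|
$$
yields \eqref{Eq-conv}.

{\bf Case (b).} Let $\mu$ be a limit law. Fix a cell with origin $\x$, and let $\nu$ be the causal kernel of Lemma \ref{Le-causal}. Take $p$ and $\theta$ from Lemma \ref{Le-separate}, and write $\omega^N$ for $\omega'$. For $\delta>0$, put
$$
H_\delta(\omega,x,y)=\int_0^{\tau_*}(\delta+|x_t-y_t|)^{p-q}\,\dif t .
$$
The time $\tau_*$ depends only on $(\omega,x)$, so $H_\delta$ is bounded and uniformly Lipschitz in $y$. For large $N$, Lemma \ref{Le-separate} gives
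$$
\bE\iint H_\delta(\omega,x,y)\,\nu_\omega(\dif x)\,\nu_{\omega^N}(\dif y)\leq C,
$$
with $C$ independent of $\delta$ and $N$.

The map $\omega\mapsto\nu_\omega$ is measurable with values in a Polish space. It is therefore a limit in probability of functions of $v$ and finitely many layers of the noise. Each such function takes the same value at $\omega$ and at $\omega^N$ for large $N$, and $\omega^N$ has the law of $\omega$. Hence $\nu_{\omega^N}\to\nu_\omega$ weakly, in probability. Letting $N\to\infty$ and then $\delta\to0$, we get
$$
\bE\iint\int_0^{\tau_*}|x_t-y_t|^{p-q}\,\dif t\ \nu_\omega(\dif x)\,\nu_\omega(\dif y)\leq C.
$$
As $p<q$, two independent samples from $\nu_\omega$ differ at almost every level $t<\tau_*$.

Since $U(\x)\neq0$, a.s. some cell of the family with origin $\x$ satisfies $U(Q)\subset\cK$. In this cell $\tau_*=h$, and every solution of \eqref{Eq-ODE} enters it properly at time $0$. Two independent samples from $\mu_\omega$ therefore differ on every interval $[0,\delta]$. This means that the law of $X|_{[0,\delta]}$ has no atoms. The remaining assertions follow, because limit laws exist and are carried by solutions.
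\end{proof}

\section{Application}\label{Sec-App}

In the plane, equation \eqref{Eq-graph} is scalar. Every solution then lies between two adapted ones, and Theorem \ref{Th-Main}(a) improves to uniqueness in the classical sense.

\begin{theorem}\label{Th-plane}
Let $d=2$, $\alpha\in(0,1/2)$, $\wp\in(0,1]$ and $\x\in\R^2$. Almost surely, all solutions of \eqref{Eq-ODE} coincide up to the first time at which they reach a zero of $U$.
\end{theorem}
\begin{proof}
Sample $X$ from a limit law. Fix a cell, and let $x$ be given by Lemma \ref{Le-causal}. Consider the maximal and the minimal solution of \eqref{Eq-graph} with initial value $x_0$. Up to level $t$, they are measurable functions of $x_0$ and of the field on $[0,t]\times\R$. So they satisfy (H) with $\theta=1$, and Lemma \ref{Le-unique}(1) applies to them. Hence, a.s., in every cell of the family that $X$ enters properly, equation \eqref{Eq-graph} has only one solution on $[0,h]$ from the entrance point.

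Let $s_*$ be the supremum of the times up to which all solutions of \eqref{Eq-ODE} agree with $X$. Suppose that $s_*<\infty$ and $U(X_{s_*})\neq0$. For $s<s_*$, all solutions starting at $X_s$ agree for a time $s_*-s$. If $X_{s_*}=X_s$ for such an $s$, then uniqueness would persist beyond $s_*$. So $X_{s_*}\notin X([0,s_*))$, and Lemma \ref{Le-cell} applies. In the cell that it provides, the graph is unique up to level $h$. Uniqueness again persists beyond $s_*$, a contradiction.
\end{proof}

For $\alpha>1/2$, the uniqueness theorem of \cite{CHR26} holds for all starting points outside the zero set at once. The next result shows that Theorem \ref{Th-plane} cannot be strengthened in this way. It holds in the interior of the whole phase \eqref{Eq-threshold}.

\begin{theorem}\label{Th-branch}
Let $d\geq2$, $\alpha\in(0,1/2)$ and $4\alpha(1+\alpha)\wp>d-2$. Almost surely, there is a dense subset of $\{U\neq0\}$ from each point of which start two solutions that differ on every initial time interval.
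\end{theorem}
\begin{proof}
Fix a cell and a small $\delta>0$. Lemma \ref{Le-causal} provides causal kernels starting from two fixed points of $\Sigma$ at distance $\delta$. Sample $x$ and $y$ independently from them. On the event $\{U(Q)\subset\cK\}$, both graphs are integral curves of $U$, and $\tau_*=h$. By Lemma \ref{Le-unique}(2), the probability that this event occurs and the graphs do not meet on $[0,h]$ is at most $C\delta^{q/2}/h$.

If the graphs meet, follow them backwards from their first common point. This gives two solutions for the field $-U$ that start at one point of $Q$ and separate immediately. Letting $\delta\to0$, we find that, a.s. on $\{U(Q)\subset\cK\}$, the set $Q$ contains such a point. Every nonempty open subset of $\{U\neq0\}$ contains the set $Q$ of a cell of the family with $U(Q)\subset\cK$. This proves the theorem for $-U$. Since $-U$ is again of the form \eqref{Eq-field}, it holds for $U$ as well.
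\end{proof}

\end{document}
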